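\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\def\bbZ{\mathbb{Z}}
\def\bbR{\mathbb{R}}
\def\bbC{\mathbb{C}}
\def\bbT{\mathbb{T}}
\def\bbF{\mathbb{F}}
\def\MM{\mathcal{M}}
\def\QQ{\mathcal{Q}}
\def\EE{\mathcal{E}}
\def\WW{\mathcal{W}}
\def\LL{\mathsf{L}}
\def\dd{\mathsf{d}}
\def\ee{\mathrm{e}}
\def\ii{\mathrm{i}}
\def\eps{\varepsilon}
\def\ch{\mathrm{ch}}
\def\Tr{\mathrm{Tr}}
\def\dist{\mathrm{dist}}
\def\Aut{\mathrm{Aut}}
\def\sk{\vspace{2mm}}

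\title{Rigidity of maps between noncommutative tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
We study smooth maps between noncommutative tori of equal dimension $n\geq 2$. For almost every $\theta$, each unital $\ast$-homomorphism from a simple smooth noncommutative $n$-torus to the smooth torus $A_\theta$ is a monomial map followed by an inner automorphism. For $n=2$ this holds precisely when the parameter is Diophantine and not quadratic. We also show that a smooth irrational rotation algebra has a proper unital $\ast$-endomorphism only if its parameter is quadratic, and we prove Elliott's conjecture on its automorphism group.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{\label{sec:intro}Introduction and summary}
Noncommutative tori are the basic toric noncommutative spaces. The smooth $n$-torus $A_\theta$ depends on a real antisymmetric matrix $\theta$, which for $n=2$ amounts to one number $\vartheta$. There is a detailed theory of its vector bundles \cite{Connes,Ell1,Rieffel}, derivations \cite{BEJ} and Morita equivalences \cite{RS}. Much less is known about the maps between two such tori, i.e.\ the unital $\ast$-homomorphisms $\varphi:A_\Theta\to A_\theta$, although homomorphisms are the fields of noncommutative sigma-models \cite{DKL,MR}. Barnes, Schenkel and Szabo \cite{BSS} constructed mapping spaces and automorphism groups of toric noncommutative spaces as sheaves, whose global points are the polynomial and torus-equivariant homomorphisms. A smooth homomorphism need be neither polynomial nor equivariant, and one would like to know which other maps exist.
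\sk

For invertible maps and Diophantine parameters this question was treated by Cuntz, Elliott, Goodman and Jorgensen \cite{CEGJ} and by Elliott \cite{Ell2}, who showed for $n=2$ that every automorphism is monomial up to an inner one. These arguments transport derivations along $\varphi$ and therefore need its inverse. Coverings with a given group of deck transformations were studied in \cite{SW}. Without such assumptions the known results suggest flexibility. The $C^\ast$-completion of an irrational two-torus has endomorphisms inducing any prescribed map on $K_1$, and Mathai and Rosenberg left open whether these can be smooth \cite[Remark 2.2]{MR}. Smooth proper endomorphisms do exist when $\vartheta$ is a quadratic irrational, see \cite{Kod2} and \cite[Theorem 3.7]{MR}; the converse was known for endomorphisms of finite index with non-trivial relative commutant. Elliott's theorem fails without the Diophantine condition \cite{Kod1}. He conjectured that it remains true if the inner automorphisms are replaced by their closure, see \cite[Remarks 2.2 and 3.4]{MR}.
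\sk

In this paper we prove that smooth maps are rigid. Let $v_g$ and $u_k$ denote the standard unitaries of $A_\Theta$ and $A_\theta$. For every $n\geq2$, almost every $\theta$ and every $\Theta$ for which $A_\Theta$ is simple, each unital $\ast$-homomorphism $\varphi:A_\Theta\to A_\theta$ has the form
\begin{flalign}\label{eqn:normalform}
\varphi(v_g)=\lambda_g~w\,u_{Lg}\,w^\ast~,
\end{flalign}
with an integer matrix $L$, phases $\lambda_g$ and a unitary $w\in A_\theta$ (Theorem \ref{theo:generic}). Nothing is assumed about the image or the index of $\varphi$, or about its distance from a monomial map. In dimension two we obtain sharp results for all irrational $\vartheta$ (Theorem \ref{theo:two}). Every map has the form \eqref{eqn:normalform} if and only if $\vartheta$ is Diophantine and not quadratic. Every endomorphism is an automorphism if and only if $\vartheta$ is not quadratic. Elliott's conjecture holds without any restriction on $\vartheta$.
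\sk

Thus, for generic tori, the polynomiality and equivariance imposed in \cite{BSS} are automatic up to an inner automorphism, once the generators of $A_\Theta$ are given the columns of $L$ as their weights. For non-quadratic $\vartheta$ our results also determine the topological sectors of the sigma-model of \cite{MR}, and they show that the action attains its minimum in each of them.
\sk

The proof studies the action of $\bbZ^n$ on $A_\theta$ by conjugation with the unitaries $\varphi(v_g)$. It is modelled on the linearization of circle diffeomorphisms by Herman \cite{Herman} and Yoccoz \cite{Yoccoz}, and the recursion in Section \ref{sec:linear} is patterned on that of Yoccoz. We define the derivative of $\varphi$ by an ergodic average, as was done for $SU(2)$-valued cocycles in \cite{Fraczek,Krikorian}. We also borrow almost flat bundles from \cite{CGM}, positive commutators from \cite{JMP}, and the treatment of flat connections from \cite{CR,Ell2}. The main new ingredient is an inequality which bounds operator norms by $L^2$-norms at suitable scales. It takes the place of the Denjoy--Koksma inequality and allows us to apply $K$-theory to projections that are only measurable.
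\sk

The paper is organized as follows. Section \ref{sec:prelim} fixes notation and introduces the derivative of a map. In Section \ref{sec:scales} we define good scales and prove the norm inequality. In Section \ref{sec:chern} we deduce integrality constraints on almost invariant projections, and in Section \ref{sec:irred} we use them to show that the image of a map has trivial commutant unless $\theta$ is arithmetically special. Section \ref{sec:linear} establishes the normal form \eqref{eqn:normalform}. Section \ref{sec:degreeone} treats maps of degree one without Diophantine conditions. The main theorems are assembled in Section \ref{sec:main}. Our arithmetic hypotheses are verified in Appendix \ref{app:arith}.

\section{\label{sec:prelim}Noncommutative torus preliminaries}
Throughout $n\geq2$. We write $\ee(t):=\exp(2\pi\ii\,t)$, denote the standard basis of $\bbZ^n$ by $e_1,\dots,e_n$, and set $Z(r):=\{g\in\bbZ^n:|g|\leq r\}$.
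\sk

For a real antisymmetric $n{\times}n$-matrix $\theta$, the algebra $A_\theta$ consists of the series $x=\sum_{k\in\bbZ^n}x_k\,u_k$ with rapidly decreasing coefficients, where the $u_k$ are unitaries with
\begin{flalign}
u_k\,u_l=\ee\big(\tfrac12\,k\cdot\theta l\big)~u_{k+l}~.
\end{flalign}
We call $k$ the frequency of $u_k$. The algebra $A_\theta$ is closed under holomorphic functional calculus in its $C^\ast$-completion, whose norm is $\|\cdot\|$. The faithful trace $\tau(x):=x_0$ defines the norm $\|x\|_2:=\tau(x^\ast x)^{1/2}$, the Hilbert space $L^2$ and the von Neumann algebra $\MM\supseteq A_\theta$. Translations and derivations are given by $\alpha_t(u_k):=\ee(t\cdot k)\,u_k$ and $\partial_j u_k:=k_j\,u_k$. They satisfy
\begin{flalign}\label{eqn:inner}
u_k^\ast\,x\,u_k=\alpha_{\theta k}(x)\quad,\qquad(\partial_jx)^\ast=-\partial_j(x^\ast)\quad,\qquad\tau\circ\partial_j=0~.
\end{flalign}
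We write $\partial=(\partial_1,\dots,\partial_n)$, and the norm of a tuple is the largest norm of an entry. The topology of $A_\theta$ is defined by the seminorms $|x|_m:=\max\|\partial_{j_1}\cdots\partial_{j_m}x\|$. The Landau--Kolmogorov inequality for the function $t\mapsto\alpha_t(x)$ gives
\begin{flalign}\label{eqn:interpolation}
|x|_l\leq C\,\|x\|^{1-l/m}~|x|_m^{l/m}\qquad(0\leq l\leq m)~.
\end{flalign}

The matrix $\theta$ is nondegenerate if $\theta k\notin\bbZ^n$ for all $0\neq k\in\bbZ^n$, which is equivalent to simplicity of $A_\theta$. For $n=2$ we write $\theta=\vartheta J$ with $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and nondegeneracy means that $\vartheta$ is irrational. The number $\vartheta$ is Diophantine if $\dist(q\vartheta,\bbZ)^{-1}$ grows at most polynomially in the integer $q\geq1$.
\begin{defi}
A smooth map is a unital $\ast$-homomorphism $\varphi:A_\Theta\to A_\theta$, where $\Theta$ and $\theta$ are nondegenerate $n{\times}n$-matrices. It is monomial if it sends the standard unitaries $v_g$ of $A_\Theta$ to multiples of $u_{Lg}$, for an integer matrix $L$. It is linearizable if $w^\ast\varphi(\,\cdot\,)\,w$ is monomial for some unitary $w\in A_\theta$.
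\end{defi}

Monomial maps with matrix $L$ exist if and only if $\Theta-L^{\top}\theta L$ has integer entries, and they are then parametrized by $n$ phases. A smooth map does not increase spectral radii, so it is contractive for the $C^\ast$-norms and hence continuous by the closed graph theorem.
\sk

We need two kinds of averages. Fix an even Schwartz function $f\geq0$ on $\bbR^n$ with integral one whose Fourier transform $\chi$ is supported in the open unit ball. For $T\geq1$ put
\begin{flalign}
S_Tx:=\int f(t)\,\alpha_{t/T}(x)\,\mathrm{d}t\quad,\qquad\omega_T(s):=T^{-n}f(s/T)~.
\end{flalign}
Then $S_Tu_k=\chi(k/T)\,u_k$. The map $S_T:\MM\to A_\theta$ is positive, unital and contractive in both norms, with $|S_Tx|_1\leq CT\,\|x\|$ and $\|x-S_Tx\|\leq C\,|x|_1/T$. Poisson summation over $g\in\bbZ^n$ gives
\begin{subequations}
\begin{flalign}
&\sum_g\omega_T(s-g)=1\quad,\qquad\sum_g\omega_T(s-g)\,g=s~,\label{eqn:moments}\\
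&\sum_g\omega_T(g)\,\ee(g\cdot t)=0\qquad\text{if }\dist(t,\bbZ^n)\geq1/T~.\label{eqn:band}
\end{flalign}
\end{subequations}

From now on we fix a smooth map $\varphi$. Constants $C$ may depend on $\varphi$ and on the number of derivatives, but not on scales or lattice vectors. Define
\begin{flalign}
U_g:=\varphi(v_g)\quad,\qquad\gamma_gx:=U_g^\ast\,x\,U_g\quad,\qquad c(g):=U_g^\ast\,\partial U_g~.
\end{flalign}
Then $\gamma$ is a trace-preserving action of $\bbZ^n$ with $\gamma_gU_{g'}=\ee(-g\cdot\Theta g')\,U_{g'}$. Its fixed point algebra $\QQ\subseteq\MM$ is the relative commutant of the image of $\varphi$. We call $\varphi$ {\em irreducible} if $\QQ=\bbC$. Since $\Theta$ is nondegenerate, $\tau(z\,U_g)=0$ for $z\in\QQ$ and $g\neq0$. In particular the $U_g$ are orthonormal.
\sk

The $n$ entries of $c(g)$ are self-adjoint, and
\begin{flalign}\label{eqn:cocycle}
c(g+g')=\gamma_{g'}c(g)+c(g')\quad,\qquad\partial\gamma_gx=\gamma_g\partial x+[\gamma_gx,c(g)]~.
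\end{flalign}
Any solution of the first identity is called a cocycle. Its value at $g$ is a sum of at most $\sqrt n\,|g|$ terms $\pm\gamma_{g'}c(e_a)$ with $|g'|\leq|g|$. Likewise $U_g$ is, up to a phase, a product of at most $\sqrt n\,|g|$ factors $U_{\pm e_a}$, so that
\begin{flalign}\label{eqn:apriori}
|U_g|_{m+1}+|c(g)|_m\leq C\,|g|^{m+1}~.
\end{flalign}
Put $P_Tx:=\sum_g\omega_T(g)\,\gamma_gx$ and $h_T:=\sum_g\omega_T(g)\,c(g)$. Averaging $c(g+g')=c(g'+g)$ over $g'$ yields
\begin{flalign}\label{eqn:average}
c(g)=h_T-\gamma_gh_T+P_Tc(g)~,\qquad\text{i.e.}\qquad\partial U_g+[h_T,U_g]=U_g\,P_Tc(g)~.
\end{flalign}
By \eqref{eqn:band} and the spectral theorem, $P_T$ converges strongly on $L^2$, as $T\to\infty$, to the conditional expectation $P_\infty$ onto $\QQ$. The function $P_\infty c(g)$ is additive in $g$.
\begin{defi}
The derivative of $\varphi$ is the $n{\times}n$-matrix $\LL$ with self-adjoint entries in $\QQ$ for which $P_\infty c(g)=\LL g$.
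\end{defi}

For large $T$ the cocycle $P_Tc(g)-\LL g$ is small in $L^2$ on the generators. Hence \eqref{eqn:average} implies
\begin{flalign}\label{eqn:ergodic}
\|c(g)-\LL g\|_2=o(|g|)\qquad(|g|\to\infty)~.
\end{flalign}
\begin{lem}\label{lem:counting}
Let $L$ be a real matrix and $\MM_L:=\{x\in\MM:\LL_{ja}\,x=L_{ja}\,x\text{ for all }j,a\}$.
\begin{itemize}
\item[a)] Let $x\in\MM_L$ and $\kappa,\eps>0$. The part of $U_g\,x$ with frequencies $|k-Lg|>\eps R$ tends to zero in $L^2$ as $R\to\infty$, uniformly for $|g|\leq\kappa R$.
\item[b)] If $x_1,\dots,x_p\in\MM_L$ satisfy $\|\sum_{i,g}a_{ig}\,U_g\,x_i\|_2^2\leq\sum_{i,g}|a_{ig}|^2$ for all finitely supported scalars $a_{ig}$, then $\sum_i\|x_i\|_2^2\leq|\det L|$.
\end{itemize}
\end{lem}
\begin{proof}
For $x'\in A_\theta$ we have $(\partial-Lg)(U_gx')=U_g\big((c(g)-Lg)\,x'+\partial x'\big)$. By \eqref{eqn:apriori} and \eqref{eqn:ergodic} its $L^2$-norm is at most $C\kappa R\,\|x-x'\|_2+o(R)$. The part considered in a) therefore has norm at most $(1+C\kappa/\eps)\,\|x-x'\|_2+o(1)$, and $\|x-x'\|_2$ can be made arbitrarily small.

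For b), let $\Pi$ project onto the frequencies within distance $\eps R$ of $L\,Z(R)$. The hypothesis gives $\sum_i\sum_{g\in Z(R)}\|\Pi\,U_gx_i\|_2^2\leq\mathrm{rank}\,\Pi$. Divide by $|Z(R)|$, use a), and let first $R\to\infty$ and then $\eps\to0$.
\end{proof}

\section{\label{sec:scales}Good scales}
The arithmetic of $\theta$ enters through the unimodular lattices
\begin{flalign}
\Lambda_\theta(R):=\big\{\big(k/R\,,\,R\,(\theta k+m)\big)\,:\,k,m\in\bbZ^n\big\}\subseteq\bbR^n\times\bbR^n\qquad(R\geq1)~.
\end{flalign}
\begin{defi}
A scale $R\geq1$ is $\rho$-good for $\theta$ if all non-zero vectors of $\Lambda_\theta(R)$ have length at least $\rho$. A good sequence is a sequence $R_j\to\infty$ of $\rho$-good scales, for a fixed $\rho>0$. It is tempered if $2R_j\leq R_{j+1}\leq R_j^\beta$ for some $\beta$ and all $j$.
\end{defi}
\begin{ex}\label{ex:convergents}
Let $n=2$ and let $p_j/q_j$ be the convergents of $\vartheta$. For $0<|k|<q_j$ one has $\dist(k\vartheta,\bbZ)\geq|q_{j-1}\vartheta-p_{j-1}|>1/(2q_j)$, so the scales $q_j$ are $\frac12$-good. Thus every irrational $\vartheta$ has a good sequence. If $\vartheta$ is Diophantine, a tail of $(q_{2j})$ is tempered.
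\end{ex}

The regularity of $x\in A_\theta$ at scale $R$ is measured by the seminorm
\begin{flalign}
\ell_R(x):=R^{-1}\,|x|_1+R\,\max_a\|\gamma_{e_a}x-x\|~,
\end{flalign}
which satisfies $\ell_R(x^\ast)=\ell_R(x)$ and $\ell_R(xy)\leq\ell_R(x)\,\|y\|+\|x\|\,\ell_R(y)$. Our basic estimate is
\begin{propo}\label{propo:DK}
For all $\rho,\eps>0$ there is a constant $C_{\rho,\eps}$ such that
\begin{flalign}
\|x\|\leq\eps\,\ell_R(x)+C_{\rho,\eps}\,\|x\|_2~,
\end{flalign}
for all $x\in A_\theta$ and all scales $R$ that are $\rho$-good for $\theta$.
\end{propo}
\begin{proof}
Let $0<\eta<1$, $Z:=Z(\eta R)$ and $T:=R/\eta$. For $g\in Z$ put $V_g:=S_RU_g$, so that $\|V_g-U_g\|\leq C\eta$ by \eqref{eqn:apriori}. Define
\begin{flalign}
y:=\frac1{|Z|}\sum_{g\in Z}V_g^\ast\,(S_Tx)\,V_g=\sum_kx_k\,Y_k\quad,\qquad Y_k:=\frac{\chi(k/T)}{|Z|}\sum_{g\in Z}V_g^\ast\,u_k\,V_g~.
\end{flalign}
Both $\|x-S_Tx\|$ and $\|x-\gamma_gx\|$, for $g\in Z$, are at most $C\eta\,\ell_R(x)$. Hence $\|x-y\|\leq C\eta\,(\ell_R(x)+\|x\|)$. The Cauchy--Schwarz inequality gives $\|y\|^2\leq\|x\|_2^2~\|\sum_kY_k^\ast Y_k\|$. It is therefore enough to bound the last norm in terms of $\rho$ and $\eta$, and then to take $\eta$ small.
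\sk

Expand $V_gV_{g'}^\ast=\sum_{|l|\leq2R}B^l_{gg'}\,u_l$, where $B^l_{gg'}=\tau(V_{g'}^\ast\,u_l^\ast\,V_g)$. By \eqref{eqn:inner},
\begin{flalign}
\sum_kY_k^\ast Y_k=\frac1{|Z|^2}\sum_{|l|\leq2R}\mu(l)\sum_{g,g'\in Z}B^l_{gg'}~V_g^\ast\,u_l\,V_{g'}\quad,\qquad\mu(l):=\sum_k\chi(k/T)^2~\ee(-k\cdot\theta l)~.
\end{flalign}
The $U_g$ are orthonormal and $S_R$ is a contraction of $L^2$, so $(a_g)\mapsto\sum_ga_gV_g$ is a contraction $\ell^2(Z)\to L^2$. Consequently each scalar matrix $B^l$ has norm at most one. The column $(V_g)_{g\in Z}$ has norm at most $|Z|^{1/2}$, so each sum over $g,g'$ has norm at most $|Z|$. By Poisson summation $\mu(l)=T^n\sum_m(f\ast f)\big(T(\theta l+m)\big)\geq0$. We obtain
\begin{flalign}
\Big\|\sum_kY_k^\ast Y_k\Big\|\leq\frac{T^n}{|Z|}\sum_{(a,b)\in\Lambda_\theta(R),~|a|\leq2}(f\ast f)(b/\eta)~.
\end{flalign}
Here $T^n/|Z|\leq C\eta^{-2n}$. The sum is bounded in terms of $\rho$, because $\Lambda_\theta(R)$ is $\rho$-separated and $f\ast f$ decreases rapidly.
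\end{proof}
\begin{cor}\label{cor:transfer}
A good sequence for $\theta$ is also a good sequence for $\Theta$.
\end{cor}
\begin{proof}
Suppose that $(g/R,R\,(\Theta g+m))$ is non-zero and has length at most $1/N$, for an integer $N\geq2$. Then $g\neq0$, so all non-zero powers of $U_g$ have trace zero and the spectrum of $U_g$ is the unit circle. The element $x:=N^{-1}\sum_{i=1}^NU_g^i$ satisfies $\|x\|=1$, $\|x\|_2=N^{-1/2}$ and $\ell_R(x)\leq C$. Proposition \ref{propo:DK} now bounds $N$ independently of $R$.
\end{proof}

\section{\label{sec:chern}Chern characters}
In this section we assume that $\theta$ has a good sequence, and $R$ runs through it. We shall attach projective modules to almost invariant projections. They are modules over $C^\infty(\bbT^n,A_\theta)$, which is the noncommutative $2n$-torus with matrix $0\oplus\theta$. Its derivations are $d_a:=(2\pi\ii)^{-1}\,\partial/\partial s_a$, where $s\in\bbT^n=\bbR^n/\bbZ^n$, together with the $\partial_j$.
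\sk

Let $\WW$ be the real exterior algebra on corresponding generators $(\epsilon_\mu)=(\sigma_1,\dots,\sigma_n,\zeta_1,\dots,\zeta_n)$, and let $\WW_\bbZ$ be its subring of integral elements. A connection $(\nabla_\mu)$ along these $2n$ derivations on a finitely generated projective right module $E$ has curvature $\bbF:=2\pi\ii\sum_{\mu<\nu}[\nabla_\mu,\nabla_\nu]\,\epsilon_\mu\epsilon_\nu$. We use the following theorems of Connes \cite{Connes} and Elliott \cite{Ell1}, see also \cite{Rieffel}. The Chern character $\ch(E):=\Tr\exp\bbF$, formed with the induced trace on endomorphisms, does not depend on the connection, and
\begin{flalign}\label{eqn:Elliott}
\exp(\iota)~\ch(E)\in\WW_\bbZ\quad,\qquad\iota:=\sum_{j<k}\theta_{jk}~\frac{\partial}{\partial\zeta_k}\,\frac{\partial}{\partial\zeta_j}~.
\end{flalign}
(In these conventions the basic Heisenberg module over a two-torus with $\vartheta>0$ has Chern character $\vartheta-\zeta_1\zeta_2$.) Let $\dd_R$ be the automorphism of $\WW$ with $\sigma_a\mapsto R\,\sigma_a$ and $\zeta_j\mapsto\zeta_j/R$, and put
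\begin{flalign}
\widehat\Theta:=\sum_{a<b}\Theta_{ab}\,\sigma_a\sigma_b\quad,\qquad\widehat\LL:=\sum_{a,j}\LL_{ja}\,\sigma_a\zeta_j\quad,\qquad\Gamma(R):=\dd_R\exp(-\widehat\Theta)\exp(-\iota)\,\WW_\bbZ~.
\end{flalign}
The lattice $\Gamma(R)$ has covolume one. It is stable under the projection $v\mapsto v^+$ onto the terms of even degree in $\sigma$.
\begin{lem}\label{lem:discrete}
There is $\rho_0>0$ such that all non-zero vectors of all $\Gamma(R)$ have length at least $\rho_0$.
\end{lem}
\begin{proof}
We use the Clifford module structure of $\WW$, as in \cite{RS}. The lattice $\WW_\bbZ$ is stable under multiplication by the generators and differentiation with respect to them. Conjugating these operators, we find that $\Gamma(R)$ is stable under
\begin{flalign}
a\cdot\zeta+b\cdot\frac{\partial}{\partial\zeta}\quad\text{for }(a,b)\in\Lambda_\theta(R)\quad,\qquad a\cdot\frac{\partial}{\partial\sigma}-b\cdot\sigma\quad\text{for }(a,b)\in\Lambda_\Theta(R)~.
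\end{flalign}
By Corollary \ref{cor:transfer} and Minkowski's second theorem, each of these two lattices contains $2n$ independent vectors of bounded length. The ordered products of the resulting $4n$ operators have bounded norms and span the Clifford algebra $\mathrm{End}(\WW)$. Applied to $0\neq v\in\Gamma(R)$ they produce $4^n$ independent vectors in $\Gamma(R)$ of length at most $C\,|v|$. Since the covolume is one, $C\,|v|\geq1$.
\end{proof}

A family in $\MM$ indexed by $R$ is {\em negligible} if it is bounded in norm and tends to zero in $L^2$. The negligible families form an ideal in the algebra of bounded families.
\begin{defi}
An almost invariant projection is a family $y_R\in A_\theta$ with $0\leq y_R\leq1$, such that $y_R^2-y_R$ and $R^{-1}\partial y_R$ are negligible and $\sup_{|g|\leq\kappa R}\|\gamma_gy_R-y_R\|_2\to0$ for every $\kappa>0$.
\end{defi}
\begin{ex}\label{ex:almost}
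If $z\in\QQ$ is a projection, then $y_R:=S_Rz$ is an almost invariant projection. Indeed $y_R\to z$ in $L^2$, and $R^{-1}\|\partial y_R\|_2\to0$ by dominated convergence in the Fourier series. A family of projections $y_R\in A_\theta$ with $\ell_R(y_R)\to0$ is another example.
\end{ex}

For $y\in\MM$ we set $v(y):=\tau\big(y\,\exp(y\,\widehat\LL\,y)\big)$.
\begin{propo}\label{propo:integrality}
Let $y_R$ be an almost invariant projection.
\begin{itemize}
\item[a)] The distance from $v(y_R)$ to $\Gamma(R)$ tends to zero.
\item[b)] If $v(y_R)^+\to r\,v(1)^+$ for a real number $r$, then $r$ is an integer.
\end{itemize}
\end{propo}
\begin{proof}
Let $\EE$ be the space of smooth functions $\xi:\bbR^n\to A_\theta$ with
\begin{flalign}
\xi(s+g)=\ee\big(\tfrac12\,s\cdot\Theta g\big)~U_g^\ast\,\xi(s)\qquad(g\in\bbZ^n)~.
\end{flalign}
The relations of the $U_g$ make these conditions consistent. So $\EE$ consists of the sections of a locally trivial bundle over $\bbT^n$ with fibre $A_\theta$, and it is a finitely generated projective right module. Its endomorphisms are the smooth functions with $x(s+g)=\gamma_gx(s)$, and $\Tr\,x=\int_{[0,1]^n}\tau(x(s))\,\mathrm{d}s$. The function $h(s):=\sum_g\omega_R(s-g)\,c(g)$ satisfies $h(s+g)=\gamma_gh(s)+c(g)$. Hence
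\begin{flalign}
\nabla_a:=d_a-\tfrac12\,(\Theta s)_a\quad,\qquad\nabla_{n+j}:=\partial_j+h_j(s)
\end{flalign}
is a connection on $\EE$. Its curvature is
\begin{flalign}
\bbF=\widehat\Theta+\sum_{a,j}\frac{\partial h_j}{\partial s_a}~\sigma_a\zeta_j+2\pi\ii\sum_{j<k}\big(\partial_jh_k-\partial_kh_j+[h_j,h_k]\big)\,\zeta_j\zeta_k~.
\end{flalign}

The following estimates are uniform in $s\in[0,1]^n$. By \eqref{eqn:moments} we have $h(s)-\LL s=\sum_g\omega_R(s-g)\,(c(g)-\LL g)$. Thus $R^{-1}h$ and $\partial h/\partial s_a-\LL e_a$ are negligible, by \eqref{eqn:apriori} and \eqref{eqn:ergodic}. So is $R^{-2}\partial h$, because $|h|_m\leq CR^{m+1}$ and $\|\partial_jh_k\|_2^2\leq\|h_k\|_2\,\|\partial_j^2h_k\|_2$. It follows that $\dd_R(\bbF-\widehat\Theta)-\widehat\LL$ is negligible.
\sk

Write $y=y_R$ and consider the endomorphism $x(s):=\sum_g\omega_R(s-g)\,\gamma_gy$ of $\EE$. The families $x-y$ and $R\,d_ax$ are negligible, as one sees by replacing $\gamma_gy$ with $\gamma_gy-y$ in the sum. By \eqref{eqn:cocycle},
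\begin{flalign}
\partial x=\sum_g\omega_R(s-g)\,\big(\gamma_g\partial y+[\gamma_gy-y,c(g)]\big)+[y,h]~,
\end{flalign}
so $R^{-1}\partial x$ is negligible as well. Moreover $\gamma_{e_a}x(s)=x(s+e_a)$, and $\|d_ax\|\leq C/R$ on all of $\bbR^n$. Therefore $\ell_R(x^2-x)$ is bounded, while $\|x^2-x\|_2\to0$. Proposition \ref{propo:DK} gives $\|x^2-x\|\to0$.

For large $R$, a contour integral around $1$ thus turns $x$ into a projection $p\in\mathrm{End}(\EE)$, and $p-y$, $R\,d_ap$ and $R^{-1}\partial p$ are negligible. The connection $p\nabla p$ on $p\,\EE$ has curvature
\begin{flalign}
\bbF_p=p\,\bbF\,p+2\pi\ii\sum_{\mu<\nu}p\,\big[[\nabla_\mu,p],[\nabla_\nu,p]\big]\,p~\epsilon_\mu\epsilon_\nu~.
\end{flalign}
Since $[\nabla_a,p]=d_ap$ and $[\nabla_{n+j},p]=\partial_jp+[h_j,p]$, the last sum becomes negligible after applying $\dd_R$. We conclude that
\begin{flalign}\label{eqn:chernlimit}
w_R:=\dd_R\big(\exp(-\widehat\Theta)~\ch(p\,\EE)\big)=v(y_R)+o(1)~.
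\end{flalign}
By \eqref{eqn:Elliott} we have $w_R\in\Gamma(R)$, which proves a).
\sk

For b), let $\bar w_R$ be the vector \eqref{eqn:chernlimit} for $y=p=1$. Choose integers $m\geq1$ and $m'$ with $|mr-m'|\,|v(1)^+|<\rho_0$. The vectors $m\,w_R^+-m'\,\bar w_R^+\in\Gamma(R)$ converge to $(mr-m')\,v(1)^+$, so they vanish for large $R$ by Lemma \ref{lem:discrete}. As $v(1)^+\neq0$, it follows that $mr=m'$ and $w_R^+=r\,\bar w_R^+$. Now set all $\sigma_a$ equal to zero. Then $\bar w_R$ becomes the rescaled Chern character of the free module $A_\theta$, which is $1$. Hence the scalar $r$ lies in $\dd_R\exp(-\iota)\,\WW_\bbZ$. Both $\dd_R$ and $\exp(\iota)$ fix scalars, so $r\in\bbZ$.
\end{proof}
\begin{cor}\label{cor:finite}
The algebra $\QQ$ is finite-dimensional. Each minimal projection $z\in\QQ$ satisfies $\LL z=L_z\,z$ for an invertible real matrix $L_z$.
\end{cor}
\begin{proof}
By Example \ref{ex:almost}, Proposition \ref{propo:integrality} a) and Lemma \ref{lem:discrete}, distinct values of $v(z)$ on projections $z\in\QQ$ are at distance at least $\rho_0$. We have $v(0)=0$ and $\tau(z)\leq|v(z)|\leq C\,\tau(z)$. So the traces of non-zero projections are bounded below, and $\QQ$ is finite-dimensional.

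For minimal $z$ we have $z\,\LL\,z=L_z\,z$ with a real matrix $L_z$, and $v(z)=\tau(z)\exp\widehat L_z$. The minimal projections of a simple summand of $\QQ$ form a connected set, so $L_z$ is constant on it. Thus the entries of $\LL$ are scalar in each summand. Lemma \ref{lem:counting} b) with $x_1=z/\|z\|_2$ gives $|\det L_z|\geq1$.
\end{proof}

If $\varphi$ is irreducible, we write $L$ for the invertible real matrix $\LL$. In this case $Lg=\tau(c(g))$.
\begin{cor}\label{cor:gap}
If $\varphi$ is irreducible, then $\|x-\tau(x)\|\leq C\,\ell_R(x)$ for all $x\in A_\theta$ and all large $R$ in the good sequence.
\end{cor}
\begin{proof}
Otherwise there are, along a subsequence, self-adjoint $x_R$ with $\|x_R\|=1$, $\tau(x_R)=0$ and $\ell_R(x_R)\to0$. We may assume that their spectra converge to a compact set $X$ in the Hausdorff metric, and that their spectral measures converge to a probability measure $\mu$ on $X$. Proposition \ref{propo:DK} gives $\sup_X|\phi|\leq C_{\rho,1}\,\|\phi\|_{L^2(\mu)}$ for polynomials $\phi$, hence for continuous functions. So every point of $X$ is an atom of mass at least $C_{\rho,1}^{-2}$, and $X$ is finite. It has at least two points, since it contains $1$ or $-1$ and $\mu$ has mean zero. A contour integral around one of them gives projections $y_R$ with $\ell_R(y_R)\to0$ and $\tau(y_R)\to r\in(0,1)$. Then $v(y_R)\to r\,v(1)$, contrary to Proposition \ref{propo:integrality} b).
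\end{proof}
\begin{cor}\label{cor:degree}
If $n=2$ and $\varphi$ is irreducible, then $L$ has integer entries and $\Theta_{12}-\vartheta\det L\in\bbZ$.
\end{cor}
\begin{proof}
The even element $w:=\exp(-\widehat\Theta)\,\ch(\EE)$ does not depend on $R$, and $\dd_Rw\to\exp\widehat L$ by \eqref{eqn:chernlimit}. This determines all its coefficients except that of $\zeta_1\zeta_2$, which vanishes because $w$ reduces to $1$ at $\sigma=0$. Hence $w=\exp\widehat L=1+\widehat L-(\det L)\,\sigma_1\sigma_2\zeta_1\zeta_2$. The coefficients of $\sigma_a\zeta_j$ and $\sigma_1\sigma_2$ in \eqref{eqn:Elliott} are then $L_{ja}$ and $\Theta_{12}-\vartheta\det L$.
\end{proof}

\section{\label{sec:irred}Irreducibility}
We now compare the matrices $L_z$ of different minimal projections. The bilinear form
\begin{flalign}
\langle(a,b),(a',b')\rangle:=a\cdot b'+a'\cdot b
\end{flalign}
takes integer values on $\Lambda_\theta(R)$ and on $\Lambda_\Theta(R)$. It is preserved by $D_K(a,b):=(Ka,(K^{\top})^{-1}b)$, for $K\in GL(n,\bbR)$. In the next definition and lemma the scales are not required to be good.
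\begin{defi}
A matrix $K\in GL(n,\bbR)$ is a multiplier of $\theta$ if there is an integer $m\geq1$ such that $m\,\langle D_K\lambda,\lambda'\rangle\in\bbZ$ whenever $\lambda$ and $\lambda'$ are limits of vectors in $\Lambda_\theta(R)$ along a common sequence $R\to\infty$. A multiplier is trivial if $K=\pm1$, or if $n=2$ and $\det K=1$.
\end{defi}
\begin{lem}\label{lem:matching}
Let $z\in\QQ$ be a non-zero projection with $\LL z=Lz$ for some $L\in GL(n,\bbR)$. There is an integer $d\geq1$ with the following property: if $\lambda$ is a limit of vectors in $\Lambda_\theta(R)$ along a sequence $R\to\infty$, then the distance from $d!\,D_L^{-1}\lambda$ to $\Lambda_\Theta(R)$ tends to zero along this sequence.
\end{lem}
\begin{proof}
Write the approximating vectors as $(k/R,R\,t)$ with $t\in\theta k+\bbZ^n$. Fix $\eps>0$ and put $Z:=Z(\eps R)$ and $r:=\tau(z)$. For $0\leq i<d$ let $g_i\in\bbZ^n$ be a point nearest to $-i\,L^{-1}k$, and let $\Pi_i$ project onto the span of the orthonormal vectors
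\begin{flalign}
r^{-1/2}~U_{g_i+g}\,z\,u_{ik}\qquad(g\in Z)~.
\end{flalign}
By Lemma \ref{lem:counting} a), these vectors have frequencies in $Z((\|L\|+2)\,\eps R)$, up to errors that tend to zero uniformly. For large $R$ the projection $\Pi$ onto these frequencies has rank at most $C_1|Z|$, with $C_1$ depending only on $L$. The operator $X:=\sum_i\Pi_i$ therefore satisfies
\begin{flalign}
\tfrac14\,d^2\,|Z|^2\leq\big(\Tr\,\Pi X\big)^2\leq C_1\,|Z|~\Tr\,X^2~.
\end{flalign}
Choose $d\geq8C_1$. Then $\Tr\,X^2\geq2d\,|Z|$, so $\Tr\,\Pi_i\Pi_{i'}\geq|Z|/d$ for some $i>i'$. Put $p:=i-i'$. The inner products between the two families have moduli $r^{-1}|\tau(U_{g''}^\ast\,z\,u_{pk})|$ with $g''=g_{i'}-g_i+g'-g$, and each $g''$ occurs for at most $|Z|$ pairs $(g,g')$. Hence
\begin{flalign}\label{eqn:overlap}
\sum_{|g''-pL^{-1}k|\leq3\eps R}\big|\tau(U_{g''}^\ast\,z\,u_{pk})\big|^2\geq r^2/d~.
\end{flalign}

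Next, \eqref{eqn:inner} gives $\gamma_g(z\,u_{pk})=z\,W\,u_{pk}$ with the unitary $W:=U_g^\ast\,\alpha_{-pt}(U_g)$. Since $Rt$ is bounded, Lemma \ref{lem:counting} a) shows that $\alpha_{-pt}(U_gz)-\ee(-pt\cdot Lg)\,U_gz\to0$ in $L^2$, uniformly for $|g|\leq\kappa R$ and any fixed $\kappa$. Also $\alpha_{-pt}(z)\to z$ in $L^2$. Thus $(W-\ee(-pt\cdot Lg))\,z\to0$ in $L^2$, and the trace property allows us to move $z$ to the left. It follows that
\begin{flalign}
\Big\|\,z\,u_{pk}-\sum_g\omega_{R/\eps}(g)~\ee(pt\cdot Lg)~\gamma_g(z\,u_{pk})\Big\|_2\longrightarrow0~.
\end{flalign}
By \eqref{eqn:band}, the sum is orthogonal to all $U_{g''}$ with $\dist(\Theta g''-pL^{\top}t,\bbZ^n)\geq\eps/R$. By Bessel's inequality these $g''$ contribute $o(1)$ to \eqref{eqn:overlap}. So for large $R$ some $g''$ satisfies both $|g''-pL^{-1}k|\leq3\eps R$ and $\dist(\Theta g''-pL^{\top}t,\bbZ^n)<\eps/R$. This means that $p\,D_L^{-1}\lambda$ is within $4\eps+o(1)$ of $\Lambda_\Theta(R)$. The claim follows because $p$ divides $d!$ and $\eps$ is arbitrary.
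\end{proof}
\begin{theo}\label{theo:irred}
If $\theta$ has a good sequence and only trivial multipliers, then every smooth map $A_\Theta\to A_\theta$ is irreducible.
\end{theo}
\begin{proof}
By Corollary \ref{cor:finite} we can write $1=\sum_iz_i$ with minimal projections $z_i\in\QQ$, which have invertible matrices $L_i$. Lemma \ref{lem:matching} and integrality of the form on $\Lambda_\Theta(R)$ give an integer $m\geq1$ with $m\,\langle D_{L_1}^{-1}\lambda,D_{L_i}^{-1}\lambda'\rangle\in\bbZ$, for all limit vectors $\lambda,\lambda'$ along a common sequence. Hence $L_iL_1^{-1}$ is a multiplier. Since it is trivial, $\widehat L_i^{\,2}=\widehat L_1^{\,2}$. Therefore
\begin{flalign}
v(1)^+=\sum_i\tau(z_i)\,\cosh\widehat L_i=\cosh\widehat L_1\quad,\qquad v(z_1)^+=\tau(z_1)~v(1)^+~.
\end{flalign}
Proposition \ref{propo:integrality} b), applied to $S_Rz_1$, gives $\tau(z_1)\in\bbZ$. So $z_1=1$ and $\QQ=\bbC$.
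\end{proof}

\section{\label{sec:linear}Linearization}
In this section $\varphi$ is irreducible and $R$ runs through a good sequence. Our aim is to show that the cocycle $b(g):=c(g)-Lg$, which has trace zero, is a smooth coboundary. We may replace $c$ by $b$ in \eqref{eqn:cocycle}, in the definition of $h_T$ and in the first identity of \eqref{eqn:average}. Induction on $m$ in \eqref{eqn:cocycle} shows that, for any $\Sigma>0$,
\begin{flalign}\label{eqn:tame}
|b(g)|_l\leq\Sigma^{l+1}\quad(0\leq l<m)\qquad\Longrightarrow\qquad|\gamma_gx|_m\leq C\sum_{l=0}^m\Sigma^{m-l}\,|x|_l~.
\end{flalign}
\begin{lem}\label{lem:uniform}
We have $\|P_Rb(e_a)\|\to0$, and $|b(g)|_m=o(|g|^{m+1})$ for every $m$.
\end{lem}
\begin{proof}
The elements $P_Rb(e_a)$ tend to zero in $L^2$, and their seminorms $\ell_R$ are bounded by \eqref{eqn:cocycle} and \eqref{eqn:apriori}. Proposition \ref{propo:DK} gives the first claim. Then \eqref{eqn:average} implies $\|b(g)\|=o(|g|)$. The second claim follows by interpolation with $|b(g)|_{m+1}\leq C|g|^{m+2}$.
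\end{proof}
\begin{lem}\label{lem:reverse}
There is $\kappa\geq4$ such that, for all large $R$ and all $x\in A_\theta$ with $\tau(x)=0$, the element $y:=P_{\kappa R}\,x$ satisfies $|y|_m\leq C\,R^{m-N}\,|y|_N$ whenever $0\leq m\leq N$.
\end{lem}
\begin{proof}
Let $T:=\kappa R$. Take a Schwartz function $f_1$ whose Fourier transform is one on the unit ball and vanishes outside the ball of radius two. By \eqref{eqn:band} we have $y=\sum_gT^{-n}f_1(g/T)\,\gamma_gy$, and hence $\|\gamma_{e_a}y-y\|\leq C\,\|y\|/T$. For large $\kappa$, Corollary \ref{cor:gap} therefore gives $\|y\|\leq CR^{-1}|y|_1$. By \eqref{eqn:interpolation} this implies $\|y\|\leq CR^{-N}|y|_N$, and a second application of \eqref{eqn:interpolation} proves the claim.
\end{proof}

Fix an integer $N\geq2$. For any real $R'\geq1$ let $\eps(R')$ be the least number $\eps\geq1/R'$ such that
\begin{flalign}
|b(g)|_m\leq\big(\eps\,(R'+|g|)\big)^{m+1}\qquad\text{for all }g\in\bbZ^n\text{ and }0\leq m<N~.
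\end{flalign}
This function is non-increasing, and it tends to zero by Lemma \ref{lem:uniform}.
\begin{propo}\label{propo:recursion}
For all large $R$ in the good sequence and all real $R'\geq R$,
\begin{subequations}
\begin{flalign}
|P_{\kappa R}\,b(e_a)|_m&\leq C\,R^m\,\eps(R)^N\qquad(0\leq m\leq N)~,\label{eqn:small}\\
\eps(R')&\leq C\,\Big(\eps(R)^N+\eps(R)\,(R/R')^{1-1/N}\Big)~.\label{eqn:recursion}
\end{flalign}
\end{subequations}
\end{propo}
\begin{proof}
Put $\eps:=\eps(R)$, $y_a:=P_{\kappa R}\,b(e_a)$ and $h:=h_{\kappa R}$. Apply \eqref{eqn:tame} with $\Sigma=\eps\,(R+|g|)\geq1$ and sum against $\omega_{\kappa R}$. This gives $|y_a|_N\leq C\,(\eps R)^N$, so \eqref{eqn:small} follows from Lemma \ref{lem:reverse}. The definition of $\eps$ also gives $|h|_m\leq C\,(\eps R)^{m+1}$ for $m<N$.
\sk

Now let $t:=\eps^NR'/R$ and $\Sigma:=R\,(t+t^{1/N})$. Then $\eps R\leq\Sigma$. Treating $t\leq1$ and $t\geq1$ separately, we also see that $R'\eps^NR^l=t\,R^{l+1}\leq\Sigma^{l+1}$ for $0\leq l<N$. We claim that $|b(g)|_m\leq C\,\Sigma^{m+1}$ for all $|g|\leq R'$ and $m<N$. By \eqref{eqn:average}, $b(g)$ is the sum of $h-\gamma_gh$ and at most $\sqrt n\,R'$ terms $\pm\gamma_{g'}y_a$ with $|g'|\leq R'$. If the claim holds in all orders below $m$, then \eqref{eqn:tame} yields
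\begin{flalign}
|b(g)|_m\leq C\sum_{l=0}^m\Sigma^{m-l}\,\big((\eps R)^{l+1}+R'\eps^NR^l\big)\leq C\,\Sigma^{m+1}~.
\end{flalign}
This proves the claim by induction. The ratio $\Sigma/R'$ is the bracket in \eqref{eqn:recursion}. It is at least $1/R'$ and decreases with $R'$. For arbitrary $g$ we apply the claim with $R'+|g|$ in place of $R'$, and obtain \eqref{eqn:recursion}.
\end{proof}
\begin{propo}\label{propo:coboundary}
If the good sequence is tempered, then $b(g)=h-\gamma_gh$ for an $n$-tuple $h$ of self-adjoint elements of $A_\theta$.
\end{propo}
\begin{proof}
Take $N\geq2\beta+3$, and let $C\geq1$ be the constant in \eqref{eqn:recursion}. Select a subsequence $(R'_i)$ by taking for $R'_{i+1}$ the first term that is at least $(4C)^4R'_i$. For large $i$ we then have $R'_{i+1}\leq(R'_i)^{\beta+1}$, and the numbers $\eps_i:=\eps(R'_i)<1$ satisfy
\begin{flalign}
\eps_{i+1}\leq\eps_i^{N-1}\qquad\text{or}\qquad\eps_{i+1}\,(R'_{i+1})^{1/4}\leq\tfrac12\,\eps_i\,(R'_i)^{1/4}~.
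\end{flalign}
Write $\eps_i=(R'_i)^{-\nu_i}$. The first alternative gives $\nu_{i+1}\geq2\nu_i$, and the second gives $\nu_{i+1}\geq\min(\nu_i,\frac14)$. So the positive numbers $\min(\nu_i,\frac14)$ do not decrease. If they stayed below $\frac14$, the first alternative could occur only finitely often, and the second would force $\eps_i\,(R'_i)^{1/4}\to0$, which is a contradiction. Thus $\nu_i\geq\frac14$ for large $i$.

Each term $R_j$ of the original sequence lies in some interval $[R'_i,(4C)^4R'_i]$, so $\eps(R_j)=O(R_j^{-1/4})$. As $N$ is arbitrarily large, \eqref{eqn:small} shows that $|P_{T_j}b(e_a)|_m=O(R_j^{-M})$ for all $m$ and $M$, where $T_j:=\kappa R_j$. By \eqref{eqn:apriori} and the cocycle identity, $|P_{T_j}b(g)|_m\leq C\,|g|^{m+1}R_j^{-M}$. Averaging \eqref{eqn:average} once more gives
\begin{flalign}
h_{T_{j+1}}-h_{T_j}=\sum_g\omega_{T_{j+1}}(g)~P_{T_j}b(g)-\sum_g\omega_{T_j}(g)~P_{T_{j+1}}b(g)~.
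\end{flalign}
The $m$-th seminorm of this difference is $O(R_j^{\beta(m+1)-M})$, which is summable for large $M$. Hence $h_{T_j}$ converges in $A_\theta$, and we pass to the limit in \eqref{eqn:average}.
\end{proof}

To a self-adjoint $n$-tuple $h$ in $A_\theta$ we associate the operators $\nabla_j:=\partial_j+h_j$ on $L^2$ and the curvature $F_{jk}:=[\nabla_j,\nabla_k]=\partial_jh_k-\partial_kh_j+[h_j,h_k]$, which has trace zero. For $F=0$ the next lemma is the step used in \cite{CR,Ell2}. The quantitative form will be needed in Section \ref{sec:degreeone}.
\begin{lem}\label{lem:flat}
For some $t\in[0,1]^n$ the operator $\Delta_t:=\sum_j(\nabla_j-t_j)^2$ has an eigenvector $\xi\in A_\theta$ with $\|\xi\|_2=1$ and eigenvalue at most $C\,\|F\|$, where $C$ depends only on $n$.
\end{lem}
\begin{proof}
The operator $\Delta_t$ is a first order perturbation of $\sum_j\partial_j^2$. So it has compact resolvent, its eigenvectors lie in $A_\theta$, and its lowest eigenvalue $\mu(t)$ is continuous in $t$. Right multiplication by the $u_k$ shows that $\mu$ is $\bbZ^n$-periodic.

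By the Dyson series, $\psi(s):=\ee(s\cdot\nabla)\,1$ is a smooth function $\bbR^n\to A_\theta$, and $\|\psi(s)\|_2=1$. Duhamel's formula gives $\|(\nabla_j-d_j)\,\psi(s)\|_2\leq C\,|s|\,\|F\|$. For a fixed bump function $\phi$ and $T>0$, the function $\Psi(s):=\phi(s/T)\,\psi(s)$ thus satisfies
\begin{flalign}
\sum_j\int\|(\nabla_j-d_j)\Psi\|_2^2~\mathrm{d}s\leq C\,\big(T^{-2}+T^2\|F\|^2\big)\int\|\Psi\|_2^2~\mathrm{d}s~.
\end{flalign}
The Fourier transform in $s$ turns $d_j$ into $t_j$. Hence $\min\mu\leq C\,(T^{-2}+T^2\|F\|^2)$, and we optimize over $T$.
\end{proof}
\begin{theo}\label{theo:linear}
If $\theta$ has a tempered good sequence, then every irreducible smooth map $A_\Theta\to A_\theta$ is linearizable.
\end{theo}
\begin{proof}
Proposition \ref{propo:coboundary} gives $\partial U_g+[h,U_g]=Lg\,U_g$. It follows that the $F_{jk}$ commute with all $U_g$. They are therefore scalars, and they vanish because their trace does. Lemma \ref{lem:flat} provides $w\in A_\theta$ with $\|w\|_2=1$ and $\partial w=(t-h)\,w$. Then $\partial(w^\ast w)=0$, so $w^\ast w=1$, and $w$ is unitary because $\tau$ is a faithful trace. Finally
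\begin{flalign}\label{eqn:conjugate}
\partial(w^\ast U_g\,w)=w^\ast\big(\partial U_g+[h,U_g]\big)\,w=Lg~w^\ast U_g\,w~.
\end{flalign}
Thus $Lg\in\bbZ^n$, and $w^\ast U_g\,w$ is a multiple of $u_{Lg}$.
\end{proof}

\section{\label{sec:degreeone}Maps of degree one}
The two results of this section require a good sequence, but not a tempered one. In dimension two they hold for every irrational $\vartheta$.
\begin{theo}\label{theo:onto}
If $\theta$ has a good sequence, then every irreducible smooth map $A_\Theta\to A_\theta$ with $|\det L|=1$ is an isomorphism.
\end{theo}
\begin{proof}
The map $\varphi$ is injective because the $U_g$ are orthonormal. Let $y\in A_\theta$. We first show that $\tau(y\,U_g)$ decreases rapidly in $g$.

Fix a vector of signs $\varsigma\in\{\pm1\}^n$ and consider those $g$ with $\varsigma_ag_a\geq0$ for all $a$. Up to a phase, $U_g=W_1\cdots W_m$, where $m=\sum_a|g_a|$ and each $W_i$ is one of the $U_{\varsigma_ae_a}$. Put $X:=(L^{\top})^{-1}\varsigma$ and consider the derivation $D:=X\cdot(\partial+[h_R,\,\cdot\,])$, which satisfies $\tau\circ D=0$. By \eqref{eqn:average}, the self-adjoint element $W_i^\ast\,DW_i$ equals $1+X\cdot P_Rb(\varsigma_ae_a)$. Using Lemma \ref{lem:uniform}, we fix $R$ so large that it is at least $\frac12$.

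Fix $N\geq1$ and put $x^\eta:=\sum_{l=0}^N(-\eta D)^lx/l!$ for $x\in A_\theta$. For small $\eta\geq0$ we have $\|W_i^\eta\|\leq1-\eta/4$ and $\mathrm{d}x^\eta/\mathrm{d}\eta=-Dx^\eta+O(\eta^N)$. In the derivative of $\tau(y^\eta\,W_1^\eta\cdots W_m^\eta)$ with respect to $\eta$, the terms containing $D$ add up to zero by the Leibniz rule. The derivative is therefore bounded by $C\,(m+1)\,\eta^N$, and
\begin{flalign}
|\tau(y\,U_g)|\leq C\,(1-\eta/4)^m+C\,(m+1)\,\eta^{N+1}~.
\end{flalign}
The choice $\eta=m^{-1/2}$ proves rapid decrease, since $N$ is arbitrary.
\sk

Consequently $\sum_g\tau(U_g^\ast y)\,U_g$ belongs to the image of $\varphi$. Its difference $x$ from $y$ is orthogonal to all $U_g$. If $x\neq0$, then Lemma \ref{lem:counting} b) applies to $x_1=1$ and $x_2=x/\|x\|$, and it gives $|\det L|>1$. Hence $x=0$.
\end{proof}
\begin{theo}\label{theo:closure}
If $\theta$ has a good sequence and $\varphi$ is a $\ast$-automorphism of $A_\theta$, then there are unitaries $w_i\in A_\theta$ such that $w_i^\ast\varphi(\,\cdot\,)\,w_i$ converges to a monomial map, pointwise in the topology of $A_\theta$.
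\end{theo}
\begin{proof}
Let $R$ run through a $\rho$-good sequence, with $\rho\leq1$. Call a family in $A_\theta$ moderate if each of its seminorms is bounded by a power of $R$, and rapidly small if each is $O(R^{-M})$ for all $M$. The rapidly small families form an ideal among the moderate ones. By interpolation between Sobolev norms, a moderate family is rapidly small as soon as its $L^2$-norm is $O(R^{-M})$ for all $M$.
\sk

The map $\varphi$ is irreducible, and every element of $A_\theta$ is a rapidly convergent series in the $U_g$. The $\gamma_g$ are conjugate under $\varphi$ to translations, so they are equicontinuous and $|c(g)|_m\leq C\,|g|$. For $T:=2R/\rho$ and $h:=h_T$ we obtain $|h|_m\leq CR$ and $|F|_m\leq CR^2$. Moreover
\begin{flalign}\label{eqn:divisors}
\dist(\theta g,\bbZ^n)\geq1/T\qquad\text{for }0<|g|\leq\rho R/2~.
\end{flalign}
By \eqref{eqn:band}, $P_T$ annihilates the corresponding $U_g$. Hence $P_Tb(e_a)$ is rapidly small. By \eqref{eqn:average} so is $\partial U_{e_a}+[h,U_{e_a}]-Le_a\,U_{e_a}$, and therefore so is $[F_{jk},U_{e_a}]$. Expand $F_{jk}$ in the $U_g$. The constant coefficient vanishes. The coefficients with $0<|g|\leq\rho R/2$ are at most $CT\max_a\|[F_{jk},U_{e_a}]\|$, by \eqref{eqn:divisors}. The remaining ones are at most $CR^2|g|^{-m}$ for every $m$. Thus $F$ is rapidly small.
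\sk

Take $t$ and $\xi$ from Lemma \ref{lem:flat}. We have $\|\partial\xi\|_2\leq CR$, and the eigenvalue equation bounds each higher Sobolev norm of $\xi$ by $CR^2$ times the preceding one. So $\xi$ is moderate. Since $\sum_j\|(\nabla_j-t_j)\xi\|_2^2\leq C\,\|F\|$, the family $(\nabla-t)\xi$ is rapidly small. The same holds for
\begin{flalign}
\partial(\xi^\ast\xi)=\xi^\ast\,(\nabla-t)\xi-\big((\nabla-t)\xi\big)^\ast\,\xi~,
\end{flalign}
and hence for $\xi^\ast\xi-1$. For large $R$, the unitary $w:=\xi\,(\xi^\ast\xi)^{-1/2}$ is defined and $w-\xi$ is rapidly small.

The computation \eqref{eqn:conjugate} now shows that $(\partial-Le_a)(w^\ast U_{e_a}w)$ is rapidly small. Therefore $Le_a\in\bbZ^n$, and $w^\ast U_{e_a}w$ differs from a multiple of $u_{Le_a}$ by a rapidly small family. Along a subsequence these multiples converge. Convergence on the generators implies pointwise convergence, because the bounds \eqref{eqn:apriori} then hold uniformly.
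\end{proof}

\section{\label{sec:main}Mapping spaces and automorphism groups}
We now combine the preceding results with the arithmetic facts proved in Appendix \ref{app:arith}.
\begin{theo}\label{theo:generic}
Let $n\geq2$. For Lebesgue almost every real antisymmetric $n{\times}n$-matrix $\theta$ the following holds. For every nondegenerate $\Theta$ of the same size, each unital $\ast$-homomorphism $A_\Theta\to A_\theta$ is linearizable. Moreover, each unital $\ast$-endomorphism of $A_\theta$ is an automorphism.
\end{theo}
\begin{proof}
Almost every $\theta$ has a tempered good sequence and only trivial multipliers. For $n=2$ this follows from Example \ref{ex:convergents} and Proposition \ref{propo:quadratic}, and for $n\geq3$ it is Proposition \ref{propo:ae}. Theorems \ref{theo:irred} and \ref{theo:linear} give the first claim. For almost every $\theta$ the numbers $1$ and $\theta_{jk}$, $j<k$, are rationally independent. If $\theta-L^{\top}\theta L$ has integer entries, then $L$ acts trivially on $\bigwedge^2\bbZ^n$, so $\det L=\pm1$ and the monomial map is invertible.
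\end{proof}

In dimension two, $K_1(A_\theta)$ is the free Abelian group on $u_{e_1}$ and $u_{e_2}$ \cite{PV}, with coordinates $U\mapsto\tau(U^\ast\partial U)$. So the matrix $L$ defined by $Lg=\tau(c(g))$ is the map induced by $\varphi$ on $K_1$. Let $\Aut(A_\theta)$ be the group of $\ast$-automorphisms, and let $\overline{\mathrm{Inn}}(A_\theta)$ be the closure of the inner ones under pointwise convergence in $A_\theta$.
\begin{theo}\label{theo:two}
Let $n=2$ and let $\vartheta$ be irrational.
\begin{itemize}
\item[a)] If $\vartheta$ is not quadratic, every smooth map $A_\Theta\to A_\theta$ is irreducible and satisfies $\Theta_{12}\equiv\vartheta\det L$ modulo $\bbZ$. It is an isomorphism if and only if $\det L=\pm1$.
\item[b)] Every unital $\ast$-endomorphism of $A_\theta$ is an automorphism if and only if $\vartheta$ is not quadratic.
\item[c)] All smooth maps $A_\Theta\to A_\theta$, for all $\Theta$, are linearizable if and only if $\vartheta$ is Diophantine and not quadratic.
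\item[d)] $\Aut(A_\theta)=\overline{\mathrm{Inn}}(A_\theta)\rtimes SL(2,\bbZ)$.
\end{itemize}
\end{theo}
\begin{proof}
Item a) follows from Example \ref{ex:convergents}, Proposition \ref{propo:quadratic}, Theorem \ref{theo:irred}, Corollary \ref{cor:degree} and Theorem \ref{theo:onto}, together with the fact that an isomorphism is invertible on $K_1$. For an endomorphism the congruence forces $\det L=1$. This proves the `if' part of b), and Theorem \ref{theo:linear} proves that of c).
\sk

For quadratic $\vartheta$ there is a non-surjective smooth unital $\ast$-endomorphism by \cite[Theorem 3.7]{MR}. It is not linearizable, because monomial endomorphisms are invertible. If $\vartheta$ is not Diophantine, we argue as in \cite{Kod1}. Choose a self-adjoint $a=\sum_{k\neq0}a_k\,u_{ke_2}\in A_\theta$ for which $|a_k|/|\ee(k\vartheta)-1|$ is unbounded, and define an automorphism by $U_{e_1}=u_{e_1}\exp(\ii a)$ and $U_{e_2}=u_{e_2}$. It has $L=1$, and the second entry of $b(me_1)$ has Fourier coefficients of modulus
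\begin{flalign}
|k\,a_k|~|\ee(mk\vartheta)-1|\,\big/\,|\ee(k\vartheta)-1|~.
\end{flalign}
So $b$ is unbounded, whereas for a linearizable map it is a coboundary. This completes b) and c).
\sk

By Corollary \ref{cor:degree}, $\varphi\mapsto L$ is a homomorphism $\Aut(A_\theta)\to SL(2,\bbZ)$. It is continuous, trivial on inner automorphisms, and split by $u_k\mapsto u_{Lk}$. Let $\varphi$ be in its kernel. By Theorem \ref{theo:closure}, $w_i^\ast\varphi(\,\cdot\,)\,w_i$ converges to a translation. The inner translations $\alpha_{\theta k}$ are dense among all translations and preserve the seminorms. After multiplying $w_i$ by suitable $u_{k_i}$, we may therefore assume that the limit is the identity. Then $w_i^\ast(\,\cdot\,)\,w_i\to\varphi^{-1}$. Hence the kernel is $\overline{\mathrm{Inn}}(A_\theta)$, which proves d).
\end{proof}
\begin{rem}
In \eqref{eqn:normalform} the matrix $L$ is determined by $\varphi$. If a unitary $w$ conjugates one monomial map to another, then $(\partial w)\,w^\ast$ commutes with all $u_{Lg}$ and is thus scalar, so $w$ is a multiple of some $u_k$. Whenever all smooth maps are linearizable, the set of smooth maps $A_\Theta\to A_\theta$ is therefore
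\begin{flalign}
\coprod_L~\big(PU(A_\theta)\times\bbT^n\big)\big/\,\bbZ^n~.
\end{flalign}
Here $PU(A_\theta)$ is the unitary group modulo scalars, and $L$ runs through the integer matrices with $\Theta\equiv L^{\top}\theta L$.
\end{rem}
\begin{rem}
The action of the sigma-model of \cite{MR} is $4\pi^2\sum_{a,j}\|c_j(e_a)\|_2^2$. It is at least $4\pi^2\sum_{a,j}L_{ja}^2$, with equality precisely for monomial maps, cf.\ Li's appendix to \cite{MR}. For non-quadratic $\vartheta$, Theorem \ref{theo:two} a) shows that the sector with $K_1$-matrix $L$ is non-empty if and only if $\Theta_{12}\equiv\vartheta\det L$. The bound is thus attained in every non-empty sector.
\end{rem}
\begin{rem}
In dimension two there remain two cases in which we have no normal form: reducible maps for quadratic $\vartheta$, and maps with $|\det L|>1$ for non-Diophantine $\vartheta$. For $n\geq3$ we do not claim that the hypotheses of Theorems \ref{theo:irred} and \ref{theo:linear} are necessary.
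\end{rem}

\appendix

\section{\label{app:arith}Arithmetic details for Section \ref{sec:main}}

\subsection{Multipliers in dimension two}
\begin{propo}\label{propo:quadratic}
Let $n=2$ and let $\vartheta$ be irrational. If $\theta$ has a multiplier $K$ with $\det K\neq1$, then $\vartheta$ is quadratic.
\end{propo}
\begin{proof}
For $(q,p)\in\bbZ^2$ put $x:=q/R$ and $y:=R\,(q\vartheta-p)$. Then $(x\,l,y\,Jl)\in\Lambda_\theta(R)$ for all $l\in\bbZ^2$. From $K^{\top}JK=(\det K)\,J$ we obtain
\begin{flalign}\label{eqn:pairing}
\big\langle D_K(x\,l,y\,Jl)\,,\,(x\,l',y\,Jl')\big\rangle=x\,y~\big(1-(\det K)^{-1}\big)~Kl\cdot Jl'~.
\end{flalign}

Suppose first that the partial quotients of $\vartheta$ are unbounded. Along a subsequence of the convergents, $q_j\,(q_j\vartheta-p_j)$ tends to zero with a fixed sign. For $R^2:=q_j/|q_j\vartheta-p_j|$ we then have $y=\pm x\to0$. So every $(l,\pm Jl)$ with $l\in\bbR^2$ is a limit vector along this sequence. The non-zero bilinear form $(1-(\det K)^{-1})\,Kl\cdot Jl'$ on $\bbR^2$ would thus take values in a discrete set, which is impossible.
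\sk

Hence the partial quotients are bounded. Put $\nu_j:=(q_j,p_j)$ and $B_j:=\{\nu_j,\,\nu_{j+1},\,\nu_j+\nu_{j+1}\}$. For $(q,p)\in B_j$ and $R=q_j$, the pair $(x,y)$ stays bounded. By \eqref{eqn:pairing} there is a constant $\mu\neq0$ such that the values of the quadratic form $\phi(q,p):=\mu\,q\,(q\vartheta-p)$ on $B_j$ are bounded and have only integer limit points. Since $\nu_j,\nu_{j+1}$ is a basis of $\bbZ^2$, there is a unique integral quadratic form $\phi_j$ whose values on $B_j$ are the nearest integers to those of $\phi$. The elements of $B_{j+1}$ have bounded coordinates in this basis, so $\phi-\phi_j$ tends to zero on $B_{j+1}$ as well. Therefore $\phi_j=\phi_{j+1}=:\phi_\infty$ for large $j$.

The form $\phi_\infty$ is non-zero, because $|\phi(\nu_j)|$ is bounded below. Its values $\phi_\infty(\nu_j)$ are bounded, and dividing by $q_j^2$ gives $\phi_\infty(1,\vartheta)=0$.
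\end{proof}

\subsection{Generic matrices in higher dimensions}
\begin{propo}\label{propo:ae}
For $n\geq3$, almost every $\theta$ has a tempered good sequence and only trivial multipliers.
\end{propo}
\begin{proof}
Let $G$ be the identity component of the isometry group of $\langle\,\cdot\,,\,\cdot\,\rangle$. It is a simple Lie group with finite centre. The space of lattices $X:=G\,\bbZ^{2n}$ carries an invariant probability measure \cite{BHC}. By Moore's theorem \cite{Moore}, every unbounded one-parameter subgroup of $G$ acts ergodically on $X$. We have
\begin{flalign}
\Lambda_\theta(R)=a_R\,n_\theta\,\bbZ^{2n}\quad,\qquad a_R:=\begin{pmatrix}R^{-1}&0\\0&R\end{pmatrix}\quad,\qquad n_\theta:=\begin{pmatrix}1&0\\\theta&1\end{pmatrix}~.
\end{flalign}
By Birkhoff's theorem, almost every point of $X$ has an equidistributed forward orbit under $a_R$, with time $\log R$. If $p\in G$ is block upper triangular, then $a_R\,p\,a_R^{-1}$ converges as $R\to\infty$, so $p$ preserves the set of such points. The map $(p,\theta)\mapsto p\,n_\theta$ is a diffeomorphism onto an open subset of $G$. By Fubini's theorem, $\Lambda_\theta(R)$ is equidistributed for almost every $\theta$.
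\sk

For such $\theta$ and all large $j$, the orbit meets a fixed compact set at some time $\log R_j\in[4^j,2\cdot4^j]$. This gives a tempered good sequence. Furthermore, every lattice in $X$ is a limit of $\Lambda_\theta(R)$ along some sequence $R\to\infty$. For a multiplier $K$ it follows that $m\,\langle D_K\,g\lambda,g\lambda'\rangle\in\bbZ$ for all $g\in G$ and $\lambda,\lambda'\in\bbZ^{2n}$. As $G$ is connected, these numbers do not depend on $g$, so $D_K$ commutes with $G$. Commuting with all $D_{K'}$, $\det K'>0$, makes $K$ a scalar. Commuting with $n_\theta$ then gives $K=\pm1$.
\end{proof}

\end{document}
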